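\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Hyp}[equation]{Hypothesis}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Que}[equation]{Question}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\K}{\mathscr K}
\newcommand{\T}{\mathscr T}
\newcommand{\B}{\mathscr B}
\newcommand{\cP}{\mathscr P}
\newcommand{\cC}{\mathscr C}
\newcommand{\cD}{\mathscr D}
\newcommand{\cU}{\mathscr U}
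\newcommand{\cV}{\mathscr V}
\newcommand{\bA}{\bar{\mathscr A}}
\newcommand{\fp}{^{\mathrm{fp}}}
\newcommand{\mK}{\mathrm{mod}\text{-}\K}
\newcommand{\unit}{\mathbf 1}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\bX}{\mathbb X}
\newcommand{\gS}{\mathfrak S}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pot}[1]{^{\otimes #1}}
\newcommand{\isoto}{\xrightarrow{\sim}}
\newcommand{\stars}{\begin{center}*\ *\ *\end{center}}

\begin{document}

\title{Tensor-triangular periodicity and telescopic Picard groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether an isomorphism between invertible objects in a homological residue field has a power that comes from a periodic self-map. We prove that it does whenever the residue field is Schur-finite, and we show that the answer is negative in general. As an application, every invertible $T(n)$-local spectrum has a power that fixes any given finite complex of type~$n$.
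\end{abstract}

\maketitle
\tableofcontents

\section*{Foreword}

Finite spectra are governed by three theorems of Devinatz, Hopkins and Smith \cite{DHS,HS}, on nilpotence, on thick subcategories and on periodicity. The first two have counterparts for all rigid tensor-triangulated categories, due to Balmer \cite{Bal05,Bal20}. This article is about the third.

We want a statement that does not depend on computations in one particular category. So we do not assume that the unit generates, and the period may be any invertible object. We do use a model.

\begin{Hyp}\label{hyp:K}
Throughout, $\K$ is a small, idempotent-complete, stably symmetric monoidal $\infty$-category in which every object $x$ has a dual~$x^\vee$. We write $\T$ for its Ind-completion. Equalities of morphisms are meant up to homotopy.
\end{Hyp}

Section~\ref{se:intro} formulates the problem and states the results. Section~\ref{se:fields} prepares the ground inside the residue field. We construct one self-map in Section~\ref{se:cons} and spread it to other objects in Section~\ref{se:spread}. Section~\ref{se:tel} contains the telescopic application and Section~\ref{se:counter} the counterexample. The one coherence argument that we need is isolated in Appendix~\ref{app}.

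\section{Introduction to tt-periodicity and statement of results}\label{se:intro}

The classical periodicity theorem starts from the unit $v_n$ in the coefficients of Morava $K$-theory. No power of $v_n$ is realized on the sphere, but some power is realized by a self-map of every finite complex of type~$n$.

In tt-geometry the role of Morava $K$-theory is played by the homological residue fields of Balmer, Krause and Stevenson~\cite{BKS}. A \emph{homological prime} is a maximal Serre $\otimes$-ideal $\B$ in the abelian category $\mK$ of finitely presented modules over the homotopy category of~$\K$. Its \emph{residue field} $\bA$ is the quotient of the category of all modules by the localizing subcategory generated by~$\B$. There is a homological tensor functor
\[
\T\to\bA,\qquad X\mapsto\bar X,
\]
and $\cP=\{x\in\K\mid\bar x=0\}$ is a prime of~$\K$. The analogue of $v_n$ is an isomorphism $u\colon\bar\ell\isoto\bar\unit$ in~$\bA$, where $\ell\in\K$ is invertible.

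\begin{Que}\label{que}
Is some power of $u$ induced by a self-map $\ell\pot q\otimes x\to x$ of a non-zero object in the local category~$\K/\cP$?
\end{Que}

Periodicity theorems have been proved one setting at a time. Hopkins and Smith~\cite{HS} use vanishing lines in the Adams spectral sequence. Palmieri and Sadofsky~\cite{PS} and A.~Krause~\cite{Kra} develop this method further, the latter for motivic spectra and for comodules. Burklund, Hausmann, Levy and Meier~\cite{BHLM} prove a periodicity theorem for equivariant spectra. Gallauer~\cite{Gal} studies the primes at which the unit itself is periodic. In the generality of Question~\ref{que} there is no spectral sequence that we could compute. We replace it by a finiteness condition on~$\bA$.

The endomorphism ring of $\bar\unit$ either contains $\bQ$ or has prime-power characteristic~$p^s$; see Remark~\ref{rem:facts}. Accordingly we set $R=\bQ$ or $R=\bZ/p^s$, and we say that $\B$ has characteristic $0$ or~$p$.

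\begin{Def}\label{def:schur}
The homological prime $\B$ is \emph{Schur-finite} if for every $x\in\K$ there are an integer $m$ and a non-zero idempotent of $R[\gS_m]$ that acts as zero on~$\bar x\pot m$.
\end{Def}

In characteristic zero this is Deligne's condition~\cite{Del}. Related conditions on $\K$ itself are used in \cite{Hys,ISF} to compare homological and triangular primes. Ours concerns a single residue field. It holds for every prime defined by a homology theory with values in graded vector spaces and a K\"unneth formula; see Lemma~\ref{lem:kunneth} and Proposition~\ref{prop:growth}.

\begin{Thm}\label{thm:main}
Let $\B$ be a Schur-finite homological prime of $\K$, let $\ell\in\K$ be invertible and let $u\colon\bar\ell\isoto\bar\unit$ be an isomorphism in~$\bA$.
\begin{enumerate}[\rm(a)]
\item There are an object $X\in\K$ with $\bar X\ne0$ and an isomorphism
\[
v\colon\ell\pot{96}\otimes X\isoto X\qquad\text{in }\K/\cP
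\]
such that $\bar v\circ(u\pot{96}\otimes\bar X)^{-1}$ is unipotent.
\item Suppose that $\B$ has characteristic $p>0$. Let $x\in\K$ be concentrated at~$\B$ (Definition~\ref{def:conc}); for instance, suppose that $x$ vanishes in all other homological residue fields. Then for $q=96p^t$ with $t\gg0$ there is an isomorphism
\[
v\colon\ell\pot q\otimes x\isoto x\qquad\text{in }\K
\]
with $\bar v=u\pot q\otimes\bar x$. Every morphism between two such objects commutes with suitable powers of their self-maps. In particular $v$ is unique up to taking powers.
\end{enumerate}
\end{Thm}

\begin{proof}
Part~(a) is Theorem~\ref{thm:exist}. Part~(b) is Theorem~\ref{thm:spread} with Lemma~\ref{lem:commute}.
\end{proof}

The freedom to choose $\ell$ is useful even in chromatic homotopy theory. The action of the $K(n)$-local Picard group on finite complexes of type~$n$ is a basic tool in its study; see \cite[\S14]{HoSt}. That study relies on descent from Morava $E$-theory and on the finiteness of homotopy groups. Neither is available $T(n)$-locally, and the two localizations differ for $n\ge2$ by~\cite{BHLS}. Our theorem needs neither.

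\begin{Thm}\label{thm:tel}
Let $p$ be a prime, let $n\ge1$ and let $J$ be an invertible $T(n)$-local spectrum. There is an integer $d$ such that, for every finite spectrum $F$ of type~$n$,
\[
J\pot q\otimes L_{T(n)}F\simeq\Sigma^{dq}L_{T(n)}F\qquad\text{for }q=96p^t,\ t\gg0.
\]
In particular, $J\pot r\otimes L_{T(n)}F\simeq L_{T(n)}F$ for some $r\ge1$.
\end{Thm}

Some hypothesis on $\B$ is necessary.

\begin{Thm}\label{thm:counter}
There are a $\bQ$-linear $\K$, a homological prime $\B$ and an invertible object $\ell$ with $\bar\ell\simeq\bar\unit$, such that no non-zero object $X$ of $\K/\cP$ satisfies $\ell\pot q\otimes X\simeq X$ for any $q\ne0$.
\end{Thm}

These two theorems are proved in Sections~\ref{se:tel} and~\ref{se:counter}.

\stars

Here is the idea behind Theorem~\ref{thm:main}\,(a). We write $u$ as the ratio of two morphisms $a$ and $b$ of $\K$ and consider the pencil $b-\lambda a$. Its cone is a family of objects over a projective line. In the residue field, the size of this family jumps at $\lambda=u$ and nowhere else. The action of a symmetric group on a tensor power turns the jump into a family that \emph{vanishes} away from $\lambda=u$. The global sections of the new family are compact, because the line is proper. The coordinate $\lambda$ acts on them, because the family misses $\lambda=\infty$. This action is the self-map.

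Using symmetric groups to turn an inequality of ranks into a vanishing statement is an idea of Jeff Smith; see \cite[\S4]{HS} and \cite[App.~C]{Rav}. Kuhn and Lloyd~\cite{KL} put it to work in chromatic fixed point theory. We apply it to a family. The difficulty is that a projective line twisted by $\ell$ is in general not commutative, so the symmetric groups need not act. The exponent $96$ provides just enough commutativity. We make no claim that it is optimal.

\section{Residue fields and symmetric groups}\label{se:fields}

\begin{Rem}\label{rem:facts}
Let $\B$ be a homological prime. We use the following facts from~\cite{BKS}.
\begin{enumerate}[\rm(a)]
\item The category $\bA$ is a Grothendieck category with a colimit-preserving tensor product, and its finitely presented objects form $\bA\fp=\mK/\B$. The functor $X\mapsto\bar X$ is homological and symmetric monoidal, and it preserves filtered colimits. Every $\bar X$ is flat, and $\bar x$ is finitely presented for $x\in\K$. See \cite[Prop.~2.13, Cor.~2.18]{BKS}.
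\item There is a morphism $\eta\colon\unit\to E$ in $\T$ such that $\bar\eta$ is a monomorphism and
\begin{equation}\label{eq:E}
\Hom_\T(X,y\otimes E)\isoto\Hom_{\bA}(\bar X,\bar y\otimes\bar E)
\end{equation}
for all $X\in\T$ and $y\in\K$. For $y=\unit$ see \cite[Cor.~2.18, Constr.~3.1]{BKS}. The general case follows by duality.
\item Every endomorphism of $\bar\unit$ is invertible or nilpotent. If $\bar x\neq0$, then the coevaluation $\bar\unit\to\bar x^\vee\otimes\bar x$ is a monomorphism. See \cite[Thm.~4.17, Lem.~4.8]{BKS}. These results are stated there for local categories, but they only require that $\bA\fp$ has no non-zero proper Serre $\otimes$-ideal.
\end{enumerate}
\end{Rem}

\begin{Lem}\label{lem:kunneth}
Let $\cV$ be an abelian monoidal category with exact tensor product and simple unit, and let $H\colon\K\to\cV$ be homological and monoidal, not necessarily symmetric. Then the kernel of the induced exact functor $\mK\to\cV$ is a homological prime. The functor $\bA\fp\to\cV$ is exact and faithful, and $\bar\unit$ is simple in~$\bA\fp$.
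\end{Lem}

\begin{proof}
The kernel is a proper Serre $\otimes$-ideal, and the last sentence is then clear. A non-zero $M\in\bA\fp$ embeds in some~$\bar y$. The adjoint morphism $M\otimes\bar y^\vee\to\bar\unit$ is non-zero, hence an epimorphism. So $M$ generates $\bA\fp$ as a Serre $\otimes$-ideal, which proves maximality.
\end{proof}

\begin{Prop}\label{prop:growth}
Suppose that for every $x\in\K$ there is a constant $c$ such that $\bar x\pot m$ has length at most $c^m$ in $\bA\fp$ for all $m\geq1$. Then $\B$ is Schur-finite.
\end{Prop}

\begin{proof}
We use Smith's partitions. Let $p$ be the characteristic of $\B$, or $p=2$ if that characteristic is zero. Consider the partition $(p-1)\cdot(t,t-1,\dots,1)$ of $m=(p-1)t(t+1)/2$. It is a $p$-core, so it defines a block of defect zero. Thus $R[\gS_m]$ has a direct factor $M_\delta(R)$, where $\delta$ is the dimension of the Specht module. All hook lengths are less than~$pt$. Since $m!\ge(m/3)^m$, the hook formula gives
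\[
\delta\ge m!/(pt)^m\ge(t/12)^m.
\]
The diagonal matrix units cut out $\delta$ isomorphic summands of $\bar x\pot m$ whose sum is direct. For $t>12c$ they must be zero.
\end{proof}

Schur-finiteness enters our proof only through the next lemma.

\begin{Lem}\label{lem:jump}
Let $\B$ be Schur-finite, and let $\unit\to w$ be a morphism of $\K$ that becomes a monomorphism in~$\bA$. Put $Y=\bar w$ and $Z=Y/\bar\unit$. Then there are $m\ge1$ and $g\in\bZ[\gS_m]$ such that $g$ acts invertibly on $Z\pot m$ and kills a non-zero direct summand of~$Y\pot m$.
\end{Lem}

\begin{proof}
The object $Z$ is the image in $\bA$ of the cone of $\unit\to w$. So it is flat, and some non-zero idempotent $e\in R[\gS_m]$ kills~$Z\pot m$. Choose $m$ minimal. Then $m\ge1$.

Filter $Y\pot m$ by the number of tensor factors that lie in~$\bar\unit$. The second layer from the top is $R[\gS_m]\otimes_{R[\gS_{m-1}]}Z\pot{(m-1)}$. Therefore $eY\pot m$ has the subquotient
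\[
eR[\gS_m]\otimes_{R[\gS_{m-1}]}Z\pot{(m-1)}.
\]
Now $eR[\gS_m]$ is a non-zero projective module over the artinian ring $R[\gS_{m-1}]$. It therefore has a summand $e'R[\gS_{m-1}]$ with $e'$ a non-zero idempotent. By minimality of $m$ we have $e'Z\pot{(m-1)}\ne0$. Hence $eY\pot m\neq0$.

If $R=\bZ/p^s$, let $g$ be a lift of $1-e$. If $R=\bQ$, let $g$ be a non-zero multiple of $1-e$ with integer coefficients.
\end{proof}

\begin{Lem}\label{lem:ratio}
Let $L\in\K$ and let $u'\colon\bar L\to\bar\unit$ be a morphism of~$\bA$. There are morphisms $a\colon\unit\to y$ and $b\colon L\to y$ in $\K$ such that $\bar a$ is a monomorphism and $\bar b=\bar a\,u'$.
\end{Lem}

\begin{proof}
By~\eqref{eq:E} there is $\eta'\colon L\to E$ with $\bar\eta'=\bar\eta\,u'$. Write $E$ as a filtered colimit of objects of~$\K$. Then $\eta$ and $\eta'$ factor through morphisms $a$ and $b$ to some stage~$y$. The morphism $\bar b-\bar a\,u'$ vanishes in the colimit and $\bar L$ is finitely presented, so it vanishes at a later stage. Finally, $\bar a$ is a monomorphism because $\bar\eta$ is.
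\end{proof}

\section{Constructing a self-map}\label{se:cons}

\begin{Hyp}\label{hyp:u}
In this section and the next, $\B$ is Schur-finite and $u\colon\bar\ell\isoto\bar\unit$ is as in Theorem~\ref{thm:main}. We put $L=\ell\pot{96}$ and \emph{identify} $\bar L$ with $\bar\unit$ by means of~$u\pot{96}$. Thus a morphism $v\colon L\pot q\otimes X\to X$ induces an endomorphism $\bar v$ of~$\bar X$.
\end{Hyp}

\begin{Not}\label{not:data}
By Lemma~\ref{lem:ratio}, choose $a\colon\unit\to y$ and $b\colon L\to y$ such that $\bar a=\bar b$ is a monomorphism. Put $w=y\otimes y$. By flatness, $a\otimes a\colon\unit\to w$ is also a monomorphism in~$\bA$. Let $Y$, $Z$, $m$ and $g$ be given by Lemma~\ref{lem:jump} for this morphism.
\end{Not}

We describe the projective line by filtering the affine line.

\begin{Cons}\label{cons:X}
Let $\cD=\Fun((\bZ,\le),\T)$ be the category of increasingly filtered objects, with Day convolution. For $x\in\K$, let $x\langle i\rangle$ be the filtered object that is constant equal to $x$ in degrees $\ge i$ and zero below. We view $a$ and $b$ as morphisms
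\[
\unit\langle0\rangle\to y\langle0\rangle\qquad\text{and}\qquad \ell\langle1\rangle\pot{96}=L\langle96\rangle\to y\langle0\rangle,
\]
and we drop $\langle0\rangle$ from the notation. Let $T=\bigoplus_{j\ge0}L\pot j\langle96j\rangle$ be the free associative algebra on~$L\langle96\rangle$.

Proposition~\ref{prop:swap} provides a morphism of $T$-bimodules $s\colon L\langle96\rangle\otimes T\to y\otimes T$, the cone $\iota\colon w\otimes T\to C$ of $s\otimes_Ts$, and an endomorphism $\sigma$ of $C\otimes_TC$ that extends the symmetry of $w\otimes w$. Write $C^m$ and $\iota^m$ for $m$-th tensor powers over~$T$.

Express $g$ as a non-commutative polynomial in the adjacent transpositions, and replace each transposition by $\sigma$ acting on the corresponding two factors. This gives a bimodule endomorphism $\gamma$ of $C^m$ with
\begin{equation}\label{eq:gamma}
\gamma\circ\iota^m=\iota^m\circ(g\otimes T)\colon\ w\pot m\otimes T\to C^m.
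\end{equation}
We need no relations between the different copies of~$\sigma$. We define
\[
\bX=\cone(\gamma).
\]
\end{Cons}

\begin{Rem}\label{rem:F}
There are two colimit-preserving symmetric monoidal functors $\cD\to\T$, namely
\[
F_1=\colim_r(-)_r\qquad\text{and}\qquad F_0=\bigoplus_r\gr_r.
\]
The functor $F_\epsilon$ sends $T$ to the free algebra on $L$ in $\T$, sends $a$ to $a$, and sends $b$ to~$\epsilon b$. When $\epsilon$ is fixed we keep the letters $T$, $s$, $C$, $\iota$, $\gamma$ for their images under~$F_\epsilon$.

Let $M$ be a left $T$-module in $\T$, that is, an object with a morphism $v_M\colon L\otimes M\to M$. Put $\mu=\epsilon-\bar v_M\in\End(\bar M)$. This endomorphism is natural in $M$, and on the module $x\otimes M$ with $x\in\K$ it is $\bar x\otimes\mu$. By Proposition~\ref{prop:swap}\,(a), the module map $s_M=s\otimes_TM$ has underlying morphism $\epsilon b\otimes M-a\otimes v_M$. Hence
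\begin{equation}\label{eq:s}
\bar s_M=\bar a\otimes\mu.
\end{equation}
Moreover $C\otimes_TM$ is the cone of the composite
\begin{equation}\label{eq:ss}
L\otimes L\otimes M\xrightarrow{L\otimes s_M}L\otimes y\otimes M\xrightarrow{s_{y\otimes M}}w\otimes M.
\end{equation}
\end{Rem}

\begin{Lem}\label{lem:vanish}
For $\epsilon\in\{0,1\}$, inverting $\mu$ on $\overline{F_\epsilon\bX}$ gives zero.
\end{Lem}

\begin{proof}
For a left module $M$, let $\Phi(M)$ be the colimit of $\bar M\to\bar M\to\cdots$ along~$\mu$. The functor $\Phi$ is homological, its values are flat, and $\Phi(x\otimes M)=\bar x\otimes\Phi(M)$.

By~\eqref{eq:s}, $\Phi$ sends~\eqref{eq:ss} to $\bar a\otimes\bar a\otimes\mu^2$. This is a monomorphism with image $\bar\unit\otimes\Phi(M)\subseteq Y\otimes\Phi(M)$. So $\iota$ identifies $\Phi(C\otimes_TM)$ with the quotient $Z\otimes\Phi(M)$ of $Y\otimes\Phi(M)$. By induction, $\iota^m$ identifies $\Phi(C^m)$ with the quotient $Z\pot m\otimes\Phi(T)$ of $Y\pot m\otimes\Phi(T)$.

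By~\eqref{eq:gamma}, the endomorphism $\Phi(\gamma)$ is therefore induced by the action of $g$ on~$Z\pot m$. This action is invertible, so $\Phi(F_\epsilon\bX)=0$.
\end{proof}

\begin{Lem}\label{lem:nonzero}
We have $\overline{F_1\bX}\ne0$.
\end{Lem}

\begin{proof}
Take $\epsilon=1$. By~\eqref{eq:E} there is a morphism $v_E\colon L\otimes E\to E$ with $\bar v_E=1$. It makes $E$ a module with $\mu=0$. By \eqref{eq:s} and~\eqref{eq:E}, both module maps in~\eqref{eq:ss} for $M=E$ are zero as morphisms of~$\T$.

The composite of two such maps is zero as a module map. Indeed, every module $N$ lies in an exact triangle
\[
T\otimes L\otimes N\to T\otimes N\to N\to\Sigma\,T\otimes L\otimes N.
\]
A module map out of $N$ that is zero in $\T$ factors through the free module on the right, and a module map that is zero in $\T$ kills every map from a free module.

Thus $\iota\otimes_TE\colon w\otimes E\to C\otimes_TE$ is a split monomorphism of modules. By induction, so is $\iota^m\otimes_TE$. It follows from~\eqref{eq:gamma} that $\overline{\gamma\otimes_TE}$ restricts to $g\otimes\bar E$ on the subobject $Y\pot m\otimes\bar E$.

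Now $g$ kills a non-zero summand $Y'$ of~$Y\pot m$. As $Y'$ is flat, it embeds in $Y'\otimes\bar E$. So $\overline{\gamma\otimes_TE}$ is not a monomorphism, and $F_1\bX\otimes_TE$ is non-zero in~$\bA$. This object is the cone of a morphism $F_1\bX\otimes L\otimes E\to F_1\bX\otimes E$, so $F_1\bX$ is non-zero in $\bA$ as well.
\end{proof}

\begin{Thm}\label{thm:exist}
There are morphisms $\alpha\colon X\to X'$ and $\beta\colon L\otimes X\to X'$ in $\K$ such that $\bar X\ne0$, the morphism $\bar\alpha$ is invertible, and $\bar\alpha^{-1}\bar\beta$ is unipotent. In particular, $\alpha^{-1}\beta\colon L\otimes X\to X$ is an isomorphism in~$\K/\cP$.
\end{Thm}

\begin{proof}
As a left module in $\cD$, the object $\bX$ is obtained by finitely many cones from modules $x\langle i\rangle\otimes T$ with $x\in\K$. It inherits two properties from these modules. Every stage $\bX_r$ belongs to~$\K$, and the action $L\otimes\gr_r\bX\to\gr_{r+96}\bX$ is an isomorphism for all $r\geq r_0$, for some~$r_0$.

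By the second property, $\mu$ restricts to a monomorphism from $\bigoplus_{r\ge r_0}\overline{\gr_r\bX}$ to itself. Lemma~\ref{lem:vanish} for $\epsilon=0$ then forces $\overline{\gr_r\bX}=0$ for $r\ge r_0$.

Put $X=\bX_{r_0}$ and $X'=\bX_{r_0+96}$. Let $\alpha$ be the transition morphism and $\beta$ the action. We have just shown that
\[
\bar X\xrightarrow{\bar\alpha}\bar X'\longrightarrow\overline{F_1\bX}
\]
are isomorphisms. They identify $1-\bar\alpha^{-1}\bar\beta$ with~$\mu$. By Lemma~\ref{lem:nonzero} we have $\bar X\neq0$. By Lemma~\ref{lem:vanish} for $\epsilon=1$, inverting $\mu$ kills the finitely presented object~$\bar X$. So $\mu$ is nilpotent. Finally, $\bar\alpha$ and $\bar\beta$ are both invertible, so the cones of $\alpha$ and $\beta$ lie in~$\cP$.
\end{proof}

\section{Spreading self-maps}\label{se:spread}

To pass from one object to many, we follow the argument of Hopkins and Smith \cite[\S3]{HS}.

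\begin{Def}\label{def:conc}
An object $x\in\K$ is \emph{concentrated at $\B$} if every morphism $f$ of $\K$ with $\bar f=0$ satisfies $f\pot j\otimes x=0$ for $j\gg0$.
\end{Def}

\begin{Rem}\label{rem:conc}
By duality it is enough to test morphisms with source~$\unit$. For a fixed~$f$, the objects $x$ with $f\pot j\otimes x=0$ for $j\gg0$ form a thick $\otimes$-ideal \cite[Prop.~2.12]{Bal10}. Hence so do the concentrated objects. By Balmer's nilpotence theorem \cite[Cor.~4.7]{Bal20}, a morphism is $\otimes$-nilpotent on $x$ if it vanishes in every homological residue field in which $x$ is non-zero. So an object that vanishes in all residue fields other than $\bA$ is concentrated at~$\B$.
\end{Rem}

For the rest of this section we assume that $\B$ has characteristic $p>0$. A \emph{$u$-self-map} of $x$ is a morphism $v\colon L\pot q\otimes x\to x$ with $\bar v=1$, where the \emph{degree} $q$ is a power of~$p$. Iterating it $p^t$ times gives another one.

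We use repeatedly the following consequence of the binomial formula. If $A$ and $B$ are commuting operators, and both $A-B$ and $p$ are nilpotent, then $A^{p^t}=B^{p^t}$ for $t\gg0$.

\begin{Lem}\label{lem:nil}
Let $x$ be concentrated at $\B$ and let $f\colon L\pot q\otimes x\to x$, with $q\ge0$, satisfy $\bar f=0$. Then some iterate of $f$ is zero. In particular, $p$ is nilpotent on $x$, the condition $\bar x=0$ implies $x=0$, and every $u$-self-map of $x$ is an isomorphism.
\end{Lem}

\begin{proof}
If $f\pot j\otimes x=0$, then $f\pot{(j+1)}=0$. The $(j+1)$-st iterate of $f$ is obtained from this tensor power by contracting $j$ copies of $x$ with their duals, so it is zero too. For the first two consequences, take $f=p^s$ and $f=1$. For the third, apply the second to the cone of the self-map.
\end{proof}

\begin{Lem}\label{lem:commute}
Let $x$ and $x'$ be concentrated at $\B$, with $u$-self-maps $v$ and $v'$ of the same degree~$q$. For $t\gg0$, every morphism $x\to x'$ intertwines $v^{p^t}$ and~$v'^{p^t}$.
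\end{Lem}

\begin{proof}
Postcomposition with $v'$ and precomposition with $v$ are commuting operators on
\[
\bigoplus_j\Hom(L\pot j\otimes x,x')=\bigoplus_j\Hom(L\pot j,x^\vee\otimes x').
\]
The symmetry of $L\otimes L$ is the identity, because $L$ is the square of an invertible object. So each of the two operators is composition with a morphism $L\pot q\otimes x^\vee\otimes x'\to x^\vee\otimes x'$. Both morphisms induce the identity in~$\bA$. By Lemma~\ref{lem:nil}, the difference of the operators is nilpotent, and so is~$p$. Hence their $p^t$-th powers agree for $t\gg0$.
\end{proof}

\begin{Thm}\label{thm:spread}
Every object concentrated at $\B$ has a $u$-self-map.
\end{Thm}

\begin{proof}
Let $\mathscr I$ be the class of concentrated objects that have a $u$-self-map. It is closed under tensoring with objects of~$\K$. It is closed under retracts: compose the self-map with the inclusion and the retraction.

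Let $x\to x'\to x''\to\Sigma x$ be an exact triangle with $x,x'\in\mathscr I$. By Lemma~\ref{lem:commute} we may choose self-maps of $x$ and $x'$ that are compatible with $x\to x'$. Complete them to a morphism of triangles, with third component~$v''$. Then $\bar v''-1$ kills the image of $\bar x'$ and takes its values in that image, so it has square zero. Thus a $p$-power iterate of $v''$ is a $u$-self-map. We have shown that $\mathscr I$ is a thick $\otimes$-ideal.

Now let $x$ be concentrated at $\B$, and take $\alpha$ and $\beta$ from Theorem~\ref{thm:exist}. The object $\cone(\alpha)\otimes x$ is concentrated at $\B$ and vanishes in $\bA$, so it is zero by Lemma~\ref{lem:nil}. Hence $(\alpha\otimes x)^{-1}(\beta\otimes x)$ is defined in~$\K$. It is unipotent in $\bA$, so a $p$-power iterate is a $u$-self-map. Thus $X\otimes x\in\mathscr I$.

Finally, let $\xi\colon W\to\unit$ be the fibre of the coevaluation $\unit\to X^\vee\otimes X$. We have $\bar\xi=0$ by Remark~\ref{rem:facts}\,(c). So $\xi\pot j\otimes x=0$ for some $j$, and $x$ is a retract of $\cone(\xi\pot j)\otimes x$. This object is an iterated extension of the objects $W\pot i\otimes X^\vee\otimes X\otimes x$ with $i<j$. Therefore $x\in\mathscr I$.
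\end{proof}

\section{Invertible telescopic spectra}\label{se:tel}

Fix a prime $p$ and a height $n\ge1$. Let $\K$ be the category of dualizable objects in~$\Sp_{T(n)}$. We use the standard fact that $L_{T(n)}F$ is a compact generator of $\Sp_{T(n)}$ when $F$ is finite of type~$n$.

A $T(n)$-equivalence is a $K(n)$-equivalence, so $K(n)_*(-)$ is a monoidal homological functor on~$\Sp_{T(n)}$. On $\K$ it takes finite-dimensional values. By Lemma~\ref{lem:kunneth} it defines a homological prime $\B$ of characteristic $p$, whose unit is simple. The length of $\bar x\pot m$ is at most $(\dim K(n)_*x)^m$. So $\B$ is Schur-finite by Proposition~\ref{prop:growth}.

\begin{Lem}\label{lem:tel-conc}
For $F$ finite of type $n$, the object $x=L_{T(n)}F$ is concentrated at~$\B$.
\end{Lem}

\begin{proof}
Let $f\colon\unit\to y$ be a morphism of $\K$ with $K(n)_*f=0$. Consider the map of spectra $f'\colon\bS\to y\wedge F\wedge DF$ given by $f$ and the coevaluation. It is zero in $K(n)$-homology.

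Its target is $K(j)$-acyclic for $j<n$, because $F$ is. The target is also $K(j)$-acyclic for $n<j\le\infty$, because the $T(n)$-local spectrum $y$ is killed by smashing with a finite complex of type $n+1$. So $K(j)_*f'=0$ for all $0\le j\le\infty$. By the nilpotence theorem \cite[Thm.~3]{HS}, a map from a finite spectrum to a $p$-local spectrum with this property is smash nilpotent.

After localizing we get $f\pot i\otimes x\pot i=0$ for some~$i$. Since $x$ is dualizable, it lies in the thick $\otimes$-ideal generated by~$x\pot i$. We conclude by Remark~\ref{rem:conc}.
\end{proof}

\begin{Lem}\label{lem:tel-shift}
For every invertible $J\in\K$ there is an integer $d$ with $\bar J\simeq\Sigma^d\bar\unit$.
\end{Lem}

\begin{proof}
Every object of $\bA\fp$ has finite length. If $z$ lies in the thick subcategory generated by $\unit$, then all composition factors of $\bar z$ are suspensions of~$\bar\unit$. This applies to $x=L_{T(n)}F$ with $F$ of type~$n$. It also applies to $J\otimes x$, which is compact and hence lies in the thick subcategory generated by~$x$.

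As $\bar x\neq0$, it has a composition factor $\Sigma^i\bar\unit$. Then $\Sigma^i\bar J$ is a composition factor of $\bar J\otimes\bar x$, so it is a suspension of~$\bar\unit$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tel}]
Take $d$ from Lemma~\ref{lem:tel-shift} and put $\ell=\Sigma^{-d}J$. By Lemma~\ref{lem:tel-conc}, Theorem~\ref{thm:main}\,(b) applies to $L_{T(n)}F$. This gives the first assertion. A $v_n$-self-map of $F$ gives an equivalence $\Sigma^kL_{T(n)}F\simeq L_{T(n)}F$ with $k>0$. The second assertion follows with $r=qk$.
\end{proof}

\section{A residue field without periodicity}\label{se:counter}

We prove Theorem~\ref{thm:counter}. The example contains a dualizable object of infinite rank. Objects of this kind also underlie the counterexamples to the Nerves of Steel Conjecture in \cite{BHR,Cou}.

\begin{Cons}
For $d\ge1$ consider the graded-commutative algebra
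\[
R_d=\bQ[x_1,\dots,x_d,\theta_1,\dots,\theta_d]/(x_ix_j,\ \theta_i\theta_j\mid1\le i,j\le d),
\]
with $x_i$ in cohomological degree $0$ and $\theta_i$ in degree~$1$. Give it a second grading by $\bZ^d$, called weight, in which $x_i$ has weight $e_i$ and $\theta_i$ has weight~$-e_i$.

Let $\K_d$ be the dg category whose objects are finitely generated free bigraded $R_d$-modules $R_d\otimes V$ equipped with an $R_d$-linear differential $D$ of degree $1$ and weight~$0$. Morphisms have weight~$0$. This category is pretriangulated and symmetric monoidal, and all its objects are dualizable.

Let $\K'\subset\prod_d\K_d$ consist of the sequences $(R_d\otimes V_d)_d$ for which the norms $|\nu|=\sum_i|\nu_i|$ of the weights $\nu$ of $V_d$ are bounded independently of~$d$. It is closed under cones, tensor products and duals. Let $\K$ be its idempotent completion.

The \emph{fibre} of $X\in\K_d$ is $H^*(X\otimes_{R_d}\bQ)$. Fix a non-principal ultrafilter on the positive integers. The fibres define a monoidal homological functor from $\K$ to the ultrapower of the category of finite-dimensional graded vector spaces. Let $\B$ be the homological prime given by Lemma~\ref{lem:kunneth}.

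Put $\omega=\sum_ix_i\theta_i$. Let $\ell$ be the sequence of free modules of rank one, on a generator of degree and weight zero, whose differential is multiplication by~$\omega$. It is invertible, and tensoring with $\ell\pot q$ replaces $D$ by $D+q\omega$.
\end{Cons}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $y$ be the sequence of free modules on generators $z_0,z_1,\dots,z_d$, with $Dz_0=0$ and $Dz_i=x_iz_0$. Here $z_0$ has degree and weight zero, and for $i\geq1$ the generator $z_i$ has degree $-1$ and weight~$e_i$. Define $a\colon\unit\to y$ and $b\colon\ell\to y$ by
\[
a(1)=z_0,\qquad b(1)=z_0-\sum_i\theta_iz_i.
\]
We have $Db(1)=\omega z_0=\omega\,b(1)$, so $b$ is a chain map. On fibres, $a$ and $b$ are injective with the same image. The functor out of $\bA\fp$ is exact and faithful, so the same holds for $\bar a$ and~$\bar b$. Hence $\bar\ell\simeq\bar\unit$.

Suppose that $\ell\pot q\otimes X\simeq X\neq0$ in~$\K/\cP$. Represent this isomorphism by morphisms $\ell\pot q\otimes X\to X'\leftarrow X$ whose cones lie in~$\cP$. After adding to this diagram its own suspension, we may assume that it lies in~$\K'$. Choose $d$ larger than the bound on the weights of $X$, such that $X_d$ has non-zero fibre and both morphisms are isomorphisms on the $d$-th fibres.

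Splitting off contractible summands, we may make the three objects of $\K_d$ minimal, meaning that their differentials vanish modulo the augmentation ideal. This ideal is nilpotent, so a morphism of minimal objects that is invertible on fibres is invertible. We obtain a minimal object $(R_d\otimes V,D)$ with $V\ne0$, all of whose weights have norm less than $d$, and an automorphism $\varphi$ of the bigraded module $R_d\otimes V$ such that
\begin{equation}\label{eq:phi}
D\varphi=\varphi\,(D+q\omega).
\end{equation}

Let $\nu$ be a weight of $V$ of maximal norm. Since $|\nu|<d$, there is an index $i$ with $\nu_i=0$. Then $\nu+e_i$ and $\nu-e_i$ have larger norm, so they are not weights of~$V$. Reduce modulo all $x_j$ and $\theta_j$ with $j\ne i$. By weight, the submodule generated by $V_\nu$ is now preserved by $D$ and $\varphi$, and on it
\[
D=x_i\theta_i\,G,\qquad\varphi=\varphi_0+x_i\theta_i\,\varphi_1,
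\]
for endomorphisms $G,\varphi_0,\varphi_1$ of $V_\nu$ with $\varphi_0$ invertible. Equation~\eqref{eq:phi} becomes $\varphi_0^{-1}G\varphi_0=G+q$. Taking ordinary traces gives $q\dim V_\nu=0$. Hence $q=0$.
\end{proof}

\appendix
\section{Almost commutative tensor algebras}\label{app}

Let $\cD$ be a stable presentably symmetric monoidal $\infty$-category. For $L\in\cD$, let $T=\bigoplus_{j\ge0}L\pot j$ be the free associative algebra on $L$, with generator $\lambda\colon L\to T$. There is an exact triangle of $T$-bimodules
\begin{equation}\label{eq:res}
T\otimes L\otimes T\xrightarrow{\lambda\otimes1-1\otimes\lambda}T\otimes T\longrightarrow T,
\end{equation}
as one checks on each power of~$L$. Even for invertible $L$, the algebra $T$ need not admit a commutative structure. The following statement is our substitute.

\begin{Prop}\label{prop:swap}
Let $\ell\in\cD$ be invertible and put $L=\ell\pot{96}$. Let $a\colon\unit\to y$ and $b\colon L\to y$ be morphisms, and put $w=y\otimes y$. There is a morphism of $T$-bimodules $s\colon L\otimes T\to y\otimes T$ with the following properties.
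\begin{enumerate}[\rm(a)]
\item The restriction of $s$ to $L=L\otimes\unit$ is $b\otimes1-a\otimes\lambda$.
\item Let $\iota\colon w\otimes T\to C$ be the cone of $s\otimes_Ts$, and let $\tau$ be the symmetry of $w\otimes w$. There is a bimodule endomorphism $\sigma$ of $C\otimes_TC$ with
\[
\sigma\circ(\iota\otimes_T\iota)=(\iota\otimes_T\iota)\circ(\tau\otimes T).
\]
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Step 1. Reduction to a category with a notion of connectivity.} Choose a small full symmetric monoidal subcategory $\cC\subset\cD$ that contains $\ell$, $\ell^{-1}$ and~$y$. Let $\cU=\Fun(\cC^{\mathrm{op}},\Sp)$ be the category of all functors, with Day convolution. The Yoneda functor $x\mapsto\Sigma^\infty_+\mathrm{Map}(-,x)$ is symmetric monoidal. The inclusion of $\cC$ extends along it to a colimit-preserving symmetric monoidal functor $\cU\to\cD$; see \cite[\S\S4.8.1--4.8.2]{HA}. It therefore suffices to prove the proposition in $\cU$, for the representable objects and morphisms.

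Give $\cU$ the pointwise t-structure. Representable objects are connective, and so are tensor products of connective objects. If $x$ is representable and $N$ is $(i+1)$-connective, then $\Hom(\Sigma^ix,N)=\pi_iN(x)=0$.

Say that a $T$-bimodule has \emph{dimension $\le k$} if it is a finite iterated extension of bimodules $\Sigma^iT\otimes x\otimes T$, with $x$ representable and $0\le i\le k$. Every morphism from such a bimodule to a $(k+1)$-connective bimodule is zero. By~\eqref{eq:res}, the bimodule $x\otimes T$ has dimension $\le1$.

\smallskip
\emph{Step 2. A commutative approximation to $T$.} The first three positive stable stems are $\bZ/2$, $\bZ/2$ and~$\bZ/24$. So the identity of $\tau_{[1,3]}\bS$ is killed by $2\cdot2\cdot24=96$. Hence multiplication by $96$ on $H\bZ$ lifts to a map $H\bZ\to\tau_{\le3}\bS$. Form the pullback
\[
G=\bS\times_{\tau_{\le3}\bS}H\bZ.
\]
Then $\pi_0G=\bZ$, we have $\pi_iG=0$ for $1\le i\le3$, and $G\to\bS$ is multiplication by $96$ on~$\pi_0$.

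Let $M=\coprod_{j\ge0}M_j$ be the $E_\infty$-monoid formed by the non-negative components of~$\Omega^\infty G$. The object $\ell$ defines a map from $\bS$ to the Picard spectrum of~$\cU$. We thus obtain a symmetric monoidal functor $M\to\cU$ with value $L\pot j$ on~$M_j$. Its colimit $A$ is a commutative algebra \cite[Thm.~2.8]{ACB}.

A point of $M_1$ gives a morphism $L\to A$, hence an algebra morphism $T\to A$. On $L\pot j$ this is the canonical morphism from the value at one point of $M_j$ to the colimit over~$M_j$. Each $M_j$ is $3$-connected. Therefore the cone of $T\to A$ is $4$-connective.

\smallskip
\emph{Step 3. Lifting from $A$ to $T$.} Restriction along $T\to A$ is a lax monoidal functor from $A$-modules to $T$-bimodules. Let $s_A\colon L\otimes A\to y\otimes A$ be the $A$-linear extension of $b\otimes1-a\otimes\lambda$. The bimodule $L\otimes T$ has dimension $\le1$, so the composite
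\[
L\otimes T\to L\otimes A\xrightarrow{s_A}y\otimes A
\]
lifts to a bimodule morphism $s\colon L\otimes T\to y\otimes T$. It satisfies~(a), because $\Hom(L,y\otimes T)\to\Hom(L,y\otimes A)$ is bijective.

Let $C_A$ be the cone of $s_A\otimes_As_A$. The morphism of arrows $s\to s_A$ induces $C\to C_A$, and then
\[
\kappa\colon C\otimes_TC\to C_A\otimes_AC_A.
\]
The morphism $\kappa$ respects finite filtrations of its source and target. On the layers it is a sum of morphisms $\Sigma^ix\otimes T\to\Sigma^ix\otimes A$, with $x$ representable and $0\le i\le2$. So $C\otimes_TC$ has dimension $\le3$, and the cone of $\kappa$ is $4$-connective.

Since $A$ is commutative, $C_A\otimes_AC_A$ has a symmetry $\sigma_A$, which is compatible with $\tau\otimes A$. By the previous paragraph there is a bimodule endomorphism $\sigma$ with $\kappa\sigma=\sigma_A\kappa$. The two sides of the equation in~(b) then agree after composition with~$\kappa$. Their difference factors through the fibre of $\kappa$, which is $3$-connective. Their source $w\otimes w\otimes T$ has dimension $\le1$, so the difference is zero.
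\end{proof}

\end{document}
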